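\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{All supercritical Liouville quantum gravity metrics\\ have the same topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the homeomorphism type of Liouville quantum gravity with matter central charge in $(1,25)$. For every parameter in this phase, the metric space of non-singular points is a.s.\ homeomorphic to one explicit space, the graph of a divergent Takagi series in two variables. This space is homogeneous and does not embed in the sphere. It has topological dimension $2$, its square has dimension $3$, and its compact subsets have dimension at most $1$.
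\end{abstract}

\section{Introduction}

\subsection{Initial overview}

Liouville quantum gravity (LQG) is a family of random geometries in the plane, built from a Gaussian free field (GFF) $h$. To obtain its distance function $D_h$, one weights Euclidean length by the exponential of $\xi$ times a mollification of $h$, renormalizes, and removes the mollification. The parameter $\xi>0$ determines an exponent $Q=Q(\xi)>0$ and the matter central charge $\mathbf c_{\rm M}=25-6Q^2$. The metric was constructed in \cite{DDDF,GM} for $\mathbf c_{\rm M}<1$, and in \cite{DGtight,Pfe,DGuniq} for $\mathbf c_{\rm M}\in[1,25)$. The value $\xi_c\approx0.41$ at which $\mathbf c_{\rm M}=1$ separates three phases:
\begin{itemize}
\item If $\xi<\xi_c$, then $D_h$ induces the Euclidean topology \cite{DDDF}.
\item If $\xi=\xi_c$, the same holds, by a theorem of Ding and Gwynne \cite{DGcrit}.
\item If $\xi>\xi_c$, there is a dense set of \emph{singular points}, each at infinite distance from every other point \cite{DGtight,Pfe}.
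\end{itemize}
This paper concerns the last, \emph{supercritical}, phase. We write $X$ for the set of non-singular points, equipped with $D_h$. A survey of the metric is given in \cite{DDG}, and the physical background of this phase is discussed in \cite{GHPR}.

Pfeffer \cite{Pfe} showed that $X$ is complete, separable and geodesic, and that its balls are non-compact and have infinite Hausdorff dimension. Its topology is strictly finer than the one it inherits from $\C$. Ding and Gwynne \cite{DGconf} showed that the complementary components of a ball are bounded by Jordan curves. So $X$ is not a surface, but these results do not say which space it is. Does its homeomorphism type depend on the sample $h$, or on $\xi$? What is its topological dimension? To our knowledge these questions have remained open, and we answer them here.

The answer to the first question is hard to guess. Infinite spikes branch off $X$ at every location and scale, at random heights, and one might expect their arrangement to carry topological invariants. There are, however, well-known random spaces with no such invariants. The Brownian map is a sphere \cite{LP}, and the scaling limits of planar maps with large faces are Sierpi\'nski carpets in the dilute phase \cite{CMR}. Those identifications rest on classical theorems about compact spaces, such as Whyburn's characterization of the carpet \cite{Why}. The space $X$ is neither locally compact nor, as we shall see, planar. We therefore supply both a model space and a theorem that recognizes it.

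\subsection{Summary of results}

Let $\|x\|$ be the distance from $x\in\R$ to $\Z$, and set
\begin{equation}\label{eq:T}
T(x,y)=\sum_{n=0}^\infty\frac{\|2^nx\|\,\|2^ny\|}{n+1}\in[0,\infty],\qquad (x,y)\in[0,1]^2 .
\end{equation}
This function vanishes on the boundary of the square. We collapse that boundary to a point $o$ and identify the quotient with the sphere $S=\C\cup\{\infty\}$ by a fixed homeomorphism. For $f:S\to[0,\infty]$ we write
\[
\Gamma(f)=\{(z,f(z)):f(z)<\infty\}\subset S\times\R .
\]
Throughout, $h$ is a whole-plane GFF with average zero on the unit circle, and we put $D_h(0,\infty)=\infty$.

\begin{theorem}\label{thm1}
Fix $\xi>\xi_c$. Almost surely, $X$ is homeomorphic to $\Gamma(T)$. Moreover, for every $\eps>0$ there are a homeomorphism $\Phi:S\to S$ with $\Phi(0)=o$ and a continuous function $u:S\to(-\eps,\eps)$ such that
\[
T(\Phi(z))=D_h(0,z)+u(z)\qquad\text{for all }z\in S,
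\]
and $z\mapsto(\Phi(z),T(\Phi(z)))$ is a homeomorphism from $X$ onto $\Gamma(T)$.
\end{theorem}

In particular, any two samples are a.s.\ homeomorphic, even when their central charges differ. The next result describes the common space.

\begin{theorem}\label{thm2}
The space $\Gamma(T)$, and hence a.s.\ the space $X$, has the following properties.
\begin{enumerate}
\item[(a)] It is homogeneous. Every homeomorphism between two of its Jordan curves extends to a homeomorphism of the whole space.
\item[(b)] Its $n$th power has topological dimension $n+1$ for every $n\ge1$. Its compact subsets have dimension at most $1$.
\item[(c)] It embeds in $\R^3$, but not in $S$.
\item[(d)] Each of its self-homeomorphisms is induced by a homeomorphism of $S$.
\end{enumerate}
\end{theorem}

The error term in Theorem~\ref{thm1} cannot be removed.

\begin{theorem}\label{thm3}
Fix $\xi>\xi_c$, and let $f':S\to[0,\infty]$ be lower semicontinuous and either deterministic or independent of $h$. Almost surely, no homeomorphism $\Phi$ of $S$ satisfies $f'\circ\Phi=D_h(0,\cdot)$.
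\end{theorem}

To prove Theorem~\ref{thm1} we identify $X$ with the graph of $D_h(0,\cdot)$. We isolate three properties which this function shares with $T$, and show that they determine a function up to a homeomorphism of $S$ and a continuous summand (Proposition~\ref{prop:unique}). The probabilistic estimates that we need are in \cite{Pfe,DGconf}. The main new step is this deterministic classification.

\begin{remark}
The closest topological precedent is the uniqueness of the Lelek fan \cite{Cha,BO}, together with the description of complete Erd\H{o}s space as the graph of a semicontinuous function \cite{KOT,DvM}. There the base is zero-dimensional and can be cut into clopen pieces. Here it is a sphere, so we match successively finer subdivisions, as in \cite{Why}, and must also control heights along the edges. The lower bound in Theorem~\ref{thm2}(b) uses Stallings' idea of approximating peripherally continuous functions by continuous ones \cite{Sta}; see also \cite{CW}.
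\end{remark}

We expect Theorem~\ref{thm3} to survive a relabelling of the radii, but we do not prove this.

\begin{conjecture}
For two independent supercritical LQG metrics, a.s.\ no homeomorphism of $S$ carries the family of balls centred at $0$ for the first metric onto the corresponding family for the second.
\end{conjecture}

\section{Preliminaries}

Topological terms, distances and diameters refer to $S$ with its spherical metric, unless we say otherwise. We use two transformation rules for $D_h$ from \cite[\S1.3]{DGuniq}. The first is \emph{Weyl scaling}: a.s., for every continuous $\psi$, the metric $D_{h+\psi}$ is obtained by weighting $D_h$-length by $e^{\xi\psi}$. The second is that for each $r>0$, a.s.\ $D_h(r\,\cdot,r\,\cdot)=D_{h(r\cdot)+Q\log r}$. We also use the following known facts.

\begin{lemma}\label{lem:input}
Let $\xi>\xi_c$. The following hold almost surely.
\begin{enumerate}
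\item[(a)] $D_h$ is lower semicontinuous on $\C\times\C$, and the identity $(\C,D_h)\to\C$ is continuous.
\item[(b)] The singular points are dense, $0\in X$, and any two points of $X$ are joined by a $D_h$-geodesic of finite length.
\item[(c)] Every round annulus with rational centre and radii contains a loop of finite $D_h$-length which separates its boundary circles.
\item[(d)] For every $z\in X$ and $\eps>0$ there is a loop $L$ separating $z$ from $\infty$ such that $D_h(z,L)$, the $D_h$-length of $L$, and the Euclidean diameter of $L$ are all less than $\eps$.
\item[(e)] For every $s>0$, each component of $\{z\in\C:D_h(0,z)>s\}$ has a Jordan curve as its boundary in $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lower semicontinuity and (c) are among the axioms in \cite[Definition 1.6]{Pfe}. A fixed point is a.s.\ non-singular; see \cite[\S1.2]{DGuniq}. The rest of (a), (b) and (d) is \cite[Propositions 1.10--1.13]{Pfe}. Part (e) is \cite[Theorem 1.4]{DGconf}.
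\end{proof}

A \emph{disk} is a component of the complement of a Jordan curve in $S$. A \emph{crosscut} of a disk $U$ is an arc which joins two distinct points of $\partial U$ and otherwise lies in $U$. By the Schoenflies theorem, a homeomorphism between the boundaries of two disks extends to their closures. A locally connected continuum which separates two points of $S$ contains a Jordan curve which separates them \cite[\S61]{Kur}.

If $U_1,\dots,U_k$ is a cover of $S$ by disks of diameter less than $1$, with no proper subcover, then
\begin{equation}\label{eq:cover}
\partial U_j\cap\ol{U_i}\ne\emptyset\quad\Longrightarrow\quad\partial U_j\cap\partial U_i\neq\emptyset .
\end{equation}
Indeed, otherwise $\partial U_j\subset U_i$. The connected set $S\setminus U_i$ then misses $\partial U_j$ and is too large to lie in $U_j$. So $U_j\subset U_i$, and $U_j$ could be discarded.

A \emph{skeleton} is a finite $2$-connected graph embedded in $S$. We subdivide edges freely, so a Jordan curve is a skeleton. We use the following standard facts; see \cite{MT}.
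\begin{itemize}
\item Every skeleton can be made polygonal by a homeomorphism of $S$. Its faces are disks, and each edge borders exactly two of them.
\item The skeletons containing a skeleton $G$ are exactly the graphs obtained from $G$ by successively adding crosscuts of faces. In particular, if $H\supset G$ is one of them and $U$ is a face of $G$, then $H\cap\ol U$ is a skeleton.
\item Two disjoint cycles of a skeleton are joined by two disjoint paths in it, which meet the cycles only at their endpoints (Menger's theorem).
\end{itemize}

Now let $f:S\to[0,\infty]$ be lower semicontinuous. A compact set $K$ is \emph{tame} if $f|_K$ is finite and continuous. Finite unions of tame sets are tame. So is the image of a path $\gamma$ for which $f\circ\gamma$ is finite and continuous. The tame sets are exactly the projections of the compact subsets of $\Gamma(f)$. We call a disk $U$ tame if $\partial U$ is tame, and then we put
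\[
m(U)=\min_{\ol U}f,\qquad M(U)=\max_{\partial U}f .
\]
A tame disk is \emph{$\delta$-flat} if $M(U)-m(U)<\delta$. This places no upper bound on $f$ inside $U$.

\begin{definition}
A \emph{landscape} is a lower semicontinuous function $f:S\to[0,\infty]$ such that
\begin{enumerate}
\item[(L1)] the set $\{f=\infty\}$ is dense;
\item[(L2)] the set $\{f\le t\}$ is connected or empty for every $t<\infty$;
\item[(L3)] for every $\delta>0$, each point of $S$ lies in a $\delta$-flat disk of diameter less than $\delta$.
\end{enumerate}
\end{definition}

These conditions are preserved by homeomorphisms of $S$. When a second landscape $f'$ is present, $m'$ and $M'$ refer to it.

\section{Proof of Theorem 1}

We first check that both functions in the theorem are landscapes.

\begin{lemma}\label{lem:lqg}
Almost surely, $f=D_h(0,\cdot)$ is a landscape, and $z\mapsto(z,f(z))$ is a homeomorphism from $X$ onto $\Gamma(f)$.
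\end{lemma}

\begin{proof}
Let $h_r$ be the average of $h$ on $\{|z|=r\}$, which for $r>1$ is centred Gaussian with variance $\log r$. The field $h(r\cdot)-h_r$ has the law of $h$. By the transformation rules, the $D_h$-distance between the circles of radii $r$ and $2r$ is $r^{\xi Q}e^{\xi h_r}$ times a positive random variable whose law does not depend on $r$. Since $Q>0$, this distance tends to $\infty$ in probability. It is a lower bound for $\inf_{|z|\ge2r}f(z)$, which is monotone in $r$. Hence a.s.\ $f(z)\to\infty$ as $z\to\infty$, and $f$ is lower semicontinuous on all of $S$. Conditions (L1) and (L2) follow from Lemma~\ref{lem:input}(a),(b).

We check (L3) at $z\in X$. The loop $L$ of Lemma~\ref{lem:input}(d) is tame, and $f<f(z)+2\eps$ on it. It contains the boundary of a bounded disk $U\ni z$ of Euclidean diameter less than $\eps$. By lower semicontinuity $m(U)\to f(z)$ as $\eps\to0$, so $M(U)-m(U)\to0$.

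Next suppose $f(z)=\infty$, and let $W_s$ be the component of $\{f>s\}$ containing $z$. It is a disk by Lemma~\ref{lem:input}(e). The function $f$ is bounded on each loop from Lemma~\ref{lem:input}(c), so $\diam W_s\to0$ as $s\to\infty$. We have $f\le s$ on $\partial W_s$. If $f(w)<s$ for some $w\in\partial W_s$, then Lemma~\ref{lem:input}(d) gives a loop in $\{f<s\}$ which separates $w$ from $z$. This is impossible because $W_s\cup\{w\}$ is connected. So $f=s$ on $\partial W_s$, and $W_s$ is $\delta$-flat for every $\delta>0$. This proves (L3).

The bijection $X\to\Gamma(f)$ is continuous by Lemma~\ref{lem:input}(a), and its inverse is clearly continuous at $(0,0)$. Let $z\in X\setminus\{0\}$ and $\eps<|z|$, and take $L$ and $U$ as above, so that $0\notin U$. A geodesic from $0$ to $w\in U\cap X$ meets $L$ at some point $v$, and $D_h(z,v)<2\eps$. Therefore
\[
D_h(z,w)\le D_h(z,v)+f(w)-f(v)\le f(w)-f(z)+4\eps .
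\]
So the inverse is continuous at $(z,f(z))$.
\end{proof}

\begin{lemma}\label{lem:T}
The function $T$ is a landscape.
\end{lemma}

\begin{proof}
Let $T_n$ be the sum of the terms of \eqref{eq:T} with index less than $n$. The functions $T_n$ are continuous on $S$ and increase to $T$, so $T$ is lower semicontinuous. The series diverges when both coordinates have the form $(j+\frac13)2^{-k}$, which gives (L1).

The \emph{$n$-grid} consists of the lines $x\in2^{-n}\Z$ and $y\in2^{-n}\Z$. On these lines $T=T_k=T_n$ for all $k\ge n$. On each square of the $n$-grid, $T_n$ is affine in each variable, and hence $T_{n+1}$ is concave in each variable. From any point of such a square we can therefore reach a corner, by a horizontal move and then a vertical move, without increasing $T_{n+1}$. Apply the same argument to $T_n$ on a square of the $(n-1)$-grid containing this corner. The two new moves follow lines of the $n$-grid, on which $T_{n+1}=T_n$. Continuing down to the $0$-grid, we reach $o$ without ever increasing $T_{n+1}$. Thus for $t\ge0$ the set $\{T\le t\}=\bigcap_n\{T_n\le t\}$ is a decreasing intersection of continua. This gives (L2).

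On an axis-parallel rectangle with sides at most $2^{1-n}$, the oscillation of $T_n$ is at most
\[
\omega_n=\sum_{k<n}\frac{2^{k-n+1}}{k+1},
\]
which tends to $0$. For $z\ne o$ and large $n$, let $U$ be the interior of the union of the closed squares of the $n$-grid that contain $z$. We have $T=T_n$ on $\partial U$ and $T\ge T_n$ in $U$, so $U$ is tame and $M(U)-m(U)\le\omega_n$. For $z=o$, use the complement of $[2^{-n},1-2^{-n}]^2$, on whose boundary $T=T_n\le\omega_n$. This gives (L3).
\end{proof}

The theorem now reduces to a deterministic statement.

\begin{proposition}\label{prop:unique}
Let $f,f'$ be landscapes. Let $J,J'$ be Jordan curves which are tame for $f,f'$ respectively, and choose $\delta$ so that $f<\delta$ on $J$ and $f'<\delta$ on $J'$. Every homeomorphism $J\to J'$ extends to a homeomorphism $\Phi$ of $S$ such that
\[
f'\circ\Phi=f+u
\]
for a continuous $u:S\to[-21\delta,21\delta]$. In particular, $(z,t)\mapsto(\Phi(z),t+u(z))$ maps $\Gamma(f)$ homeomorphically onto $\Gamma(f')$.
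\end{proposition}

The proof needs several lemmas, in all of which $f$ is a landscape. The first four construct tame curves with controlled heights. Tame curves can meet each other infinitely often, so even the existence of a fine finite subdivision requires an argument.

\begin{lemma}\label{lem:fine}
For every tame skeleton $G$ and every $\delta>0$, there is a tame skeleton $H\supset G$ whose faces are $\delta$-flat and have diameter less than $\delta$.
\end{lemma}

\begin{proof}
We may assume $\delta<1$. Put $\eps=\delta/3$. Choose $r<\min(\delta,\diam G)$ so that $f$ oscillates by less than $\eps$ on subsets of $G$ of diameter at most $r$. Take a cover $U_1,\dots,U_k$ of $S$ by $\eps$-flat disks of diameter less than $r$, with no proper subcover. The set $P=G\cup\bigcup_j\partial U_j$ is tame.

If $G$ meets $\ol{U_i}$, then it meets $\partial U_i$, since it is connected and has larger diameter. The same holds for each $\partial U_j$, by \eqref{eq:cover}. It follows that $f<M(U_i)+\eps<m(U_i)+2\eps$ on $P\cap\ol{U_i}$. By lower semicontinuity of $f$ and continuity of $f|_P$, there is an open set $N_i\supset\ol{U_i}$ of diameter less than $\delta$ such that
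\[
f>m(U_i)-\eps\ \text{ on }\ol{N_i},\qquad f<m(U_i)+2\eps\ \text{ on }P\cap\ol{N_i}.
\]
So it suffices to find a skeleton $H$ with $G\subset H\subset P$, each of whose faces lies in some $N_i$.

Choose compact sets $K_i\subset U_i$ whose interiors cover $S$. Choose $\eta>0$ smaller than the distance from $\partial U_i$ to $K_i\cup(S\setminus N_i)$ for every $i$. Start with $H=G$. As long as there is an untreated index $i$ with $H\cap U_i\ne\emptyset$, treat it as follows.

The graph $H$ has points on both sides of $\partial U_i$ and has no cut point, so it meets $\partial U_i$ at least twice. The closures of the components of $\partial U_i\setminus H$ are therefore crosscuts $c_1,c_2,\dots$ of faces of $H$. Join the endpoints of $c_l$ by a path $p_l$ in $H$. If there are infinitely many $c_l$, their diameters tend to $0$, and since $H$ is a finite graph we can arrange that $\diam p_l\to0$. Add to $H$ the finitely many $c_l$ with $\diam(c_l\cup p_l)\ge\eta$. The result is again a skeleton.

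Replace each remaining $c_l$ by $p_l$ in a parametrization of $\partial U_i$. This gives a continuous loop in the new $H$ which is pointwise within $\eta$ of the original loop. For $x\in K_i$ and $y\notin N_i$, the two loops are homotopic in $S\setminus\{x,y\}$. Hence the new $H$ separates $K_i$ from $S\setminus N_i$.

When the procedure stops, let $F$ be a face of $H$. A point of $\partial F$ lies in the interior of some $K_i$, and this $i$ has been treated. Since $F$ meets $K_i$, it lies in $N_i$.
\end{proof}

\begin{lemma}\label{lem:cross}
Let $U$ be a tame disk and $t>M(U)$. Any two distinct points $a,b\in\partial U$ are joined by a tame crosscut of $U$ on which $f<t$.
\end{lemma}

\begin{proof}
Let $I\subset\partial U$ be a closed arc with endpoints $p,q$, and let $\eta>0$. We first find a tame crosscut in the $\eta$-neighbourhood of $I$, with endpoints within $\eta$ of $p$ and $q$, on which $f<\max_If+\eta$.

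Prolong $I$ in $\partial U$ by disjoint closed arcs $I_p\ni p$ and $I_q\ni q$ of diameter less than $\eta$. By Lemma~\ref{lem:fine}, take a tame skeleton containing $\partial U$ whose faces are $\eta$-flat and have diameter less than both $\eta$ and $\dist(I,\partial U\setminus(I_p\cup I\cup I_q))$. Make $p$ and $q$ vertices. Let $Z$ be the sum modulo $2$ of the boundaries of those faces in $U$ whose closures meet $I$. Each edge of $I$ belongs to $Z$. An edge inside $U$ with an endpoint on $I$ borders two of these faces, so it does not belong to $Z$.

All degrees in $Z$ are even. After deleting the edges of $I$, we are thus left with a graph containing a path from $p$ to $q$, and this path meets $\partial U$ only in $I_p\cup I_q$. Its portion from the last visit to $I_p$ until the next visit to $I_q$ is a crosscut. It lies on the boundaries of $\eta$-flat faces whose closures meet $I$, so it satisfies the required bound.

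Now let $\gamma:\R\to\partial U$ parametrize an open arc from $a$ to $b$. Apply the preceding construction to $I_k=\gamma([2k,2k+3])$, $k\in\Z$, with tolerances $\eta_k<t-M(U)$ tending to $0$ as $|k|\to\infty$. If the $\eta_k$ are small enough, the resulting crosscuts $c_k$ and $c_{k+1}$ have interlaced endpoints, so they meet at a point $x_k\in U$. Concatenate the subarcs of $c_k$ from $x_{k-1}$ to $x_k$. This gives a path from $a$ to $b$, otherwise contained in $U$, on which $f<t$.

The function $f$ is continuous along this path. At $a$ and $b$ this follows from lower semicontinuity, the bound $f<\max_{I_k}f+\eta_k$ on $c_k$, and continuity of $f|_{\partial U}$. Any arc from $a$ to $b$ in the image of the path is the desired crosscut.
\end{proof}

\begin{lemma}\label{lem:trunc}
Let $U$ be a tame disk, $t\ge M(U)$ and $\delta>0$.
\begin{enumerate}
\item[(a)] Let $H\supset\partial U$ be a tame skeleton with $\delta$-flat faces. Call a face $E\subset U$ \emph{low} if $m(E)\le t$, and let $H_t$ be the union of the boundaries of the low faces. Then $H_t$ is a skeleton containing $\partial U$, and $f<t+\delta$ on $H_t$. Every face $V\subset U$ of $H_t$ is either a low face of $H$ or satisfies $m(V)>t$. In both cases $V$ is $\delta$-flat.
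\item[(b)] There are a tame disk $V$ with $\ol V\subset U$ and $t<m(V)\le M(V)<t+\delta$, and two disjoint tame arcs crossing the annulus $U\setminus\ol V$ from $\partial U$ to $\partial V$, on which $f<t+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The continuum $\{f\le t\}$ contains $\partial U$, so $K=\{f\le t\}\cap\ol U$ is connected. The low faces are the faces in $U$ whose closures meet $K$. For $x\in K$, the faces in $U$ whose closures contain $x$ are all low, and they can be listed so that consecutive ones share an edge. Since $K$ is connected, any two low faces are joined by a chain of low faces in which consecutive ones share an edge. Hence $H_t$ is $2$-connected. It contains $\partial U$, and flatness gives $f<t+\delta$ on it. If a face $V\subset U$ of $H_t$ is not a low face of $H$, then $\ol V$ is a finite union of closures of faces of $H$ which are not low. So $m(V)>t$.

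(b) By (L1) and lower semicontinuity, $f>t$ on a non-empty open subset of $U$. By Lemma~\ref{lem:fine} we can choose $H$ so fine that some face in $U$ is not low. Then $H_t$ has a face $V\subset U$ with $m(V)>t$. Its closure misses $\partial U$ because $t\ge M(U)$. Menger's theorem in $H_t$ supplies the arcs.
\end{proof}

\begin{lemma}\label{lem:curve}
If $f(z)<\infty$ and $\eps>0$, then $z$ lies on a tame Jordan curve on which $f<f(z)+\eps$.
\end{lemma}

\begin{proof}
Put $\delta_n=2^{-n-1}\eps$, and take a $\delta_0$-flat disk $U_0\ni z$. Suppose we have a $\delta_n$-flat disk $U_n\ni z$. Take a tame skeleton $H\supset\partial U_n$ whose faces are $\delta_{n+1}$-flat and have diameter less than $\min(\delta_{n+1},\dist(z,\partial U_n))$. Apply Lemma~\ref{lem:trunc}(a) in $U_n$ with $t=f(z)+\delta_n$. Then $f<f(z)+2\delta_n$ on $H_t$, and every face whose closure contains $z$ is low.

If $z\in H$, the boundary of such a face is the required curve. Otherwise let $U_{n+1}$ be the face containing $z$, and choose two disjoint arcs of $H_t$ which cross from $\partial U_n$ to $\partial U_{n+1}$.

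Suppose the construction never stops. On each $\partial U_n$ with $n\ge1$, connect the ends of the two incoming arcs to those of the two outgoing arcs by disjoint, possibly degenerate, subarcs. Connect the two ends on $\partial U_0$ by a subarc. All these arcs, together with $z$, form a Jordan curve. On its part in $\ol{U_n}$ we have $f<f(z)+2\delta_n$. With lower semicontinuity, this shows that the curve is tame.
\end{proof}

The next three lemmas copy a given graph into a tame disk. We do this first at nearly constant height, then with heights prescribed by a step function, and finally with heights prescribed by another landscape.

\begin{lemma}\label{lem:flat}
Let $\Delta$ be a disk and $H$ a skeleton with $\partial\Delta\subset H\subset\ol\Delta$. Let $U$ be a tame disk and $t>M(U)$. Every homeomorphism $\phi:\partial\Delta\to\partial U$ extends to a homeomorphism $\ol\Delta\to\ol U$ such that $\phi(H)$ is tame and $f<t$ on $\phi(H)$.
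\end{lemma}

\begin{proof}
Build $H$ from $\partial\Delta$ one crosscut at a time. By Lemma~\ref{lem:cross}, each crosscut can be copied in the corresponding face in $U$, with the corresponding endpoints and with $f<t$. The two new faces are tame and again satisfy $M<t$. At the end, extend over the faces by the Schoenflies theorem.
\end{proof}

When $\Delta\subset\C$ is a bounded polygonal disk, the lemma also applies to any finite union $H\subset\ol\Delta$ of segments and points. Indeed, by adding straight crosscuts along finitely many lines, we obtain a skeleton in $\ol\Delta$ containing $H\cup\partial\Delta$.

\begin{lemma}\label{lem:steps}
Let $\Delta\subset\C$ be a bounded polygonal disk, and let $H\subset\ol\Delta$ be a finite union of segments and points. Let
\[
\ol\Delta=W_0\supset W_1\supset\dots\supset W_{N+1}=\emptyset,
\]
where each $W_k$ is a finite union of disjoint closed polygonal disks and $W_{k+1}\subset\operatorname{int}W_k$. Let $U$ be a tame disk with $t\le m(U)\le M(U)<t+\delta$. Every homeomorphism $\phi:\partial\Delta\to\partial U$ extends to a homeomorphism $\ol\Delta\to\ol U$ such that $\phi(H)$ is tame and
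\[
t+k\delta\le f\circ\phi<t+(k+2)\delta\quad\text{on }H\cap(W_k\setminus W_{k+1}),\qquad 0\le k\le N .
\]
\end{lemma}

\begin{proof}
We induct on $N$. If $W_1=\emptyset$, use Lemma~\ref{lem:flat}. Otherwise cut $\Delta$, by successive polygonal crosscuts avoiding $W_1$, into disks each containing exactly one component of $W_1$. Copy these crosscuts in $U$ with $f<t+\delta$, using Lemma~\ref{lem:flat}. The resulting pieces of $U$ satisfy the same hypothesis as $U$. So we may assume that $W_1$ is a single closed disk.

Apply Lemma~\ref{lem:trunc}(b) at level $t+\delta$. We obtain a disk $V$ with $t+\delta<m(V)\le M(V)<t+2\delta$, and two arcs which cut $U\setminus\ol V$ into tame disks $U_1,U_2$ with $M(U_i)<t+2\delta$. From the $\phi$-preimages of their endpoints on $\partial U$, draw two disjoint polygonal arcs across $\Delta\setminus W_1$. They cut this annulus into disks $\Delta_1,\Delta_2$. Extend $\phi$ over these arcs and over $\partial W_1$ so that, with suitable numbering, $\phi(\partial\Delta_i)=\partial U_i$ and $\phi(\partial W_1)=\partial V$.

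Extend over $\Delta_1$ and $\Delta_2$ by Lemma~\ref{lem:flat} with the bound $t+2\delta$. Since $m(U)\ge t$, this gives the assertion for $k=0$. Extend over $W_1$ by the induction hypothesis, applied to $V$ with $t+\delta$ in place of $t$.
\end{proof}

\begin{lemma}\label{lem:copy}
Let $f,f'$ be landscapes, and let $U,U'$ be $\delta$-flat disks for $f,f'$ respectively. Let $H$ be a skeleton, tame for $f$, with $\partial U\subset H\subset\ol U$. Every homeomorphism $\phi:\partial U\to\partial U'$ extends to a homeomorphism $\ol U\to\ol{U'}$ such that $\phi(H)$ is tame for $f'$ and
\[
\bigl|f'\circ\phi-f-\bigl(m'(U')-m(U)\bigr)\bigr|<2\delta\quad\text{on }H .
\]
\end{lemma}

\begin{proof}
After a homeomorphism of $S$, we may assume that $H$ is polygonal and $U$ is bounded in $\C$. Write $m=m(U)$. For $k\ge1$ set
\[
O_k=U\cap\{f>m+k\delta\},\qquad A_k=H\cap\{f\ge m+(k+1)\delta\}.
\]
The set $O_k$ is open. Its complement is the union of the connected sets $S\setminus U$ and $\{f\le m+k\delta\}$, both of which contain $\partial U$. Thus the components of $O_k$ are simply connected. Consequently each compact subset of $O_k$ lies in the interior of a finite union of disjoint closed polygonal disks contained in $O_k$.

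Since $H$ is tame, $A_k$ is a compact subset of $O_k$, and there is $N$ such that $A_k=\emptyset$ for $k>N$. Put $W_{N+1}=\emptyset$. For $k=N,\dots,1$, choose such a union of disks $W_k\subset O_k$ whose interior contains $A_k\cup W_{k+1}$. Put $W_0=\ol U$. Then
\[
m+k\delta\le f<m+(k+2)\delta\quad\text{on }H\cap(W_k\setminus W_{k+1}).
\]
Now apply Lemma~\ref{lem:steps} to $f'$ and $U'$, with $t=m'(U')$.
\end{proof}

A \emph{$\delta$-matching} of $f$ with $f'$ consists of a skeleton $G$ and a homeomorphism $\Phi$ of $S$ such that, for each face $U$ of $G$, the disks $U$ and $\Phi(U)$ are $\delta$-flat for $f$ and $f'$ respectively. The \emph{offset} of $U$ is $m'(\Phi(U))-m(U)$. The pair $(\Phi(G),\Phi^{-1})$ is then a $\delta$-matching of $f'$ with $f$, with opposite offsets.

\begin{lemma}\label{lem:refine}
Given a $\delta$-matching $(G,\Phi)$, there is a $\delta/2$-matching $(G^*,\Phi^*)$ such that:
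\begin{enumerate}
\item[(i)] $G^*\supset G$, $\Phi^*=\Phi$ on $G$, and $\Phi^*(U)=\Phi(U)$ for each face $U$ of $G$;
\item[(ii)] the faces of $G^*$ have diameter less than $\delta/2$;
\item[(iii)] the offset of each face of $G^*$ is within $10\delta$ of the offset of the face of $G$ containing it.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fine}, take $H\supset G$ whose faces are $\delta/2$-flat for $f$ and have diameter less than $\delta/2$. Apply Lemma~\ref{lem:copy} in every face of $G$, with the boundary values given by $\Phi$. This yields a homeomorphism $\Psi$ of $S$. Let $U$ be a face of $G$ with offset $a$, let $E\subset U$ be a face of $H$, and put $U'=\Phi(U)$ and $E'=\Psi(E)$.

We claim that $E'$ is $6\delta$-flat. Since $|f'\circ\Psi-f-a|<2\delta$ on $\partial E$, the oscillation of $f'$ on $\partial E'$ is less than $5\delta$. Let $b=\min_{\partial E'}f'$. It suffices to show $m'(E')\ge b-\delta$, which is clear if $b\le m'(U')+\delta$. Otherwise $b>M'(U')$. For $M'(U')\le t<b$, the connected set $\{f'\le t\}$ contains $\partial U'$ and misses $\partial E'$, so it misses $E'$. Thus $m'(E')=b$, which proves the claim. Comparing $m(E)$ and $m'(E')$ with the values at a point of $\partial E$ and its image, we get
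\begin{equation}\label{eq:offset}
-8\delta<m'(E')-m(E)-a<3\delta .
\end{equation}

It remains to improve the flatness for $f'$ without losing it for $f$. Apply Lemmas~\ref{lem:fine} and~\ref{lem:trunc}(a) to $f'$ in $E'$, with $t=M'(E')$. We obtain a skeleton $L'$ with $\partial E'\subset L'\subset\ol{E'}$ whose faces in $E'$ are $\delta/2$-flat, and on which $f'<m'(E')+7\delta$. We have $M(E)<m(E)+\delta/2$. So Lemma~\ref{lem:flat} extends $\Psi^{-1}|_{\partial E'}$ to a homeomorphism $\ol{E'}\to\ol E$ which carries $L'$ to a tame skeleton $L$ on which $f<m(E)+\delta/2$. Define $\Phi^*$ on $\ol E$ to be its inverse, and let $G^*$ be the union of the skeletons $L$ over all faces $E$.

A face $V\subset E$ of $G^*$ satisfies $m(E)\le m(V)\le M(V)<m(E)+\delta/2$, so it is $\delta/2$-flat. Its image is $\delta/2$-flat and satisfies $0\le m'(\Phi^*(V))-m'(E')<7\delta$. Together with \eqref{eq:offset}, these bounds give (iii). Properties (i) and (ii) hold by construction.
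\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Put $G_0=J$, and extend the given map to a homeomorphism $\Phi_0$ of $S$. Since $f,f'\ge0$, this is a $\delta$-matching with offsets in $(-\delta,\delta)$. Let $\delta_n=2^{-n}\delta$. Apply Lemma~\ref{lem:refine} repeatedly, exchanging the roles of $f$ and $f'$ at each step. We obtain $\delta_n$-matchings $(G_n,\Phi_n)$ for which the largest face diameters of both $G_n$ and $\Phi_n(G_n)$ tend to $0$.

For a face $U$ of $G_n$ and $k\ge n$, we have $\Phi_k(\ol U)=\Phi_n(\ol U)$. Hence $(\Phi_n)$ and $(\Phi_n^{-1})$ converge uniformly, to mutually inverse maps. The limit $\Phi$ is a homeomorphism which agrees with $\Phi_n$ on $G_n$ and maps $\ol U$ into $\Phi_n(\ol U)$.

For each $z\in S$, choose nested faces $U_n$ of $G_n$ with $z\in\ol{U_n}$. By lower semicontinuity,
\[
m(U_n)\to f(z)\quad\text{and}\quad m'(\Phi_n(U_n))\to f'(\Phi(z))\qquad\text{in }[0,\infty].
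\]
By (iii), the offsets of the $U_n$ converge to a real number $u(z)$, and the $n$th offset is within $20\delta_n$ of $u(z)$. Therefore $f'(\Phi(z))=f(z)+u(z)$ and $|u(z)|\le21\delta$.

If two faces of $G_n$ have a common boundary point $x$, both offsets are within $\delta_n$ of $f'(\Phi(x))-f(x)$. For $w$ sufficiently close to $z$, every closed face of $G_n$ containing $w$ also contains $z$. It follows that $|u(w)-u(z)|\le42\delta_n$ for such $w$. So $u$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Lemmas~\ref{lem:lqg} and~\ref{lem:T}, the functions $f=D_h(0,\cdot)$ and $T$ are landscapes. Put $\delta=\eps/22$. Since $f(0)=T(o)=0$, Lemma~\ref{lem:curve} gives tame Jordan curves $J\ni0$ and $J'\ni o$ with $f<\delta$ on $J$ and $T<\delta$ on $J'$. Apply Proposition~\ref{prop:unique} to a homeomorphism $J\to J'$ sending $0$ to $o$. Then compose with the homeomorphism $X\to\Gamma(f)$ of Lemma~\ref{lem:lqg}.
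\end{proof}

\section{Proof of Theorem 2}

Let $f$ be any landscape, and put $\Gamma=\Gamma(f)$ and $Y=\{f<\infty\}\subset S$. The set $Y$ is dense by (L3). We identify $\Gamma$ with $Y$ as a set, keeping in mind that their topologies differ. We need two lemmas.

\begin{lemma}\label{lem:sides}
If $U$ is a tame disk, then $Y\cap U$ is connected in $\Gamma$. Consequently $\Gamma\setminus\partial U$ has exactly two components, $Y\cap U$ and $Y\setminus\ol U$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:curve}, two given points of $Y\cap U$ lie on non-degenerate tame arcs $\alpha,\beta\subset U$. Take a continuum $K\subset U$ containing both arcs. Take a tame skeleton whose faces have diameter less than $\diam\alpha$, $\diam\beta$ and $\dist(K,\partial U)$. Consider the faces whose closures meet $K$. The union of their boundaries is a tame connected subset of $U$ which meets both $\alpha$ and $\beta$. This proves the first assertion. For the second, apply the first to both sides of $\partial U$.
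\end{proof}

\begin{lemma}\label{lem:block}
Let $g=f/(1+f)$, with $g=1$ where $f=\infty$. The graph of $g$ meets every continuum $K\subset S\times\R$ which meets both $S\times\{-1\}$ and $S\times\{2\}$.
\end{lemma}

\begin{proof}
Suppose that the graph misses $K$. We construct a continuous function $S\to[0,1]$ whose graph also misses $K$, which contradicts the connectedness of $K$.

For each $z$ choose $\eps_z>0$ and a tame disk $U_z\ni z$ of diameter less than $1$ such that
\[
\bigl(\ol{U_z}\times I_z\bigr)\cap K=\emptyset,\qquad |g-g(z)|<\eps_z\ \text{ on }\partial U_z,
\]
where $I_z=[g(z)-3\eps_z,g(z)+3\eps_z]\cap[0,1]$. In the second condition, the lower bound on $g$ comes from lower semicontinuity. The upper bound comes from (L3) if $f(z)<\infty$, and is automatic otherwise. Take a finite subcover $U_1,\dots,U_k$ with no proper subcover, numbered so that $\eps_1\le\dots\le\eps_k$. Set
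\[
C_i=\ol{U_i}\setminus\bigcup_{j<i}U_j,\qquad B_i=C_i\cap\bigcup_{j\le i}\partial U_j .
\]
The function $g$ is continuous on the compact set $B_i$. By \eqref{eq:cover} and the ordering, it maps $B_i$ into $I_i$. Extend $g|_{B_i}$ to a continuous map $C_i\to I_i$ by Tietze's theorem. The closed sets $C_i$ cover $S$. For $j<i$ we have $C_i\cap C_j\subset\partial U_j$, and hence $C_i\cap C_j\subset B_i\cap B_j$. The extensions therefore agree on overlaps, and together they give the required function.
\end{proof}

For part (b) we use these facts about the dimension of separable metric spaces \cite[\S\S1.5, 1.8]{Eng}. Dimension is monotone, and subadditive under products. A countable union of closed subsets of dimension at most $n$ has dimension at most $n$. A subset of $S$ with empty interior has dimension at most $1$. Finally, Mazurkiewicz's theorem states that if $A\subset\R^{n+2}$ has dimension at most $n$, then any two points outside $A$ lie in a continuum disjoint from $A$.

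\begin{proof}[Proof of Theorem~\ref{thm2}]
(a) Jordan curves in $\Gamma$ are the same as tame Jordan curves in $S$. The extension property is thus Proposition~\ref{prop:unique} with $f'=f$. Every point of $\Gamma$ lies on such a curve by Lemma~\ref{lem:curve}, so $\Gamma$ is homogeneous.

\smallskip
(b) By (L1), $\dim Y\le1$. A compact subset of $\Gamma$ projects homeomorphically into $Y$, so it has dimension at most $1$. Consider the continuous injection
\[
\Gamma^n\to Y^n\times\R,\qquad(z_1,\dots,z_n)\mapsto\Bigl(z_1,\dots,z_n,\sum_if(z_i)\Bigr).
\]
If the images of a sequence converge to the image of a point, then lower semicontinuity forces each summand to converge to its value at that point. So this map is an embedding, and $\dim\Gamma^n\le n+1$.

Let $\widehat\Gamma$ be the graph of the function $g$ in Lemma~\ref{lem:block}. Suppose that $\widehat\Gamma\times\R^{n-1}$ had dimension at most $n$. Mazurkiewicz's theorem would give a continuum in $\C\times\R\times\R^{n-1}$ which avoids this set and joins $(0,-1,0)$ to $(0,2,0)$. Its projection to $\C\times\R$ would contradict Lemma~\ref{lem:block}. Hence $\dim(\widehat\Gamma\times\R^{n-1})\ge n+1$.

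The space $\widehat\Gamma$ is the union of its closed subsets $\{g=1\}$ and $\{g\le1-1/k\}$, $k\ge1$. The first is zero-dimensional, by (L3). Each of the others is homeomorphic to a subset of $\Gamma$. By the countable sum theorem, $\dim(\Gamma\times\R^{n-1})\ge n+1$. Since $\Gamma$ contains an arc, $\Gamma\times\R^{n-1}$ embeds in $\Gamma^n$. This proves (b).

\smallskip
(c) We have $\Gamma\subset S\times\R$, and the latter is homeomorphic to $\R^3\setminus\{0\}$. Suppose that $\iota:\Gamma\to S$ is an embedding. Fix distinct $z,w\in Y$ and $1/n$-flat disks $U_n\ni z$ of diameter less than $1/n$. The curves $\partial U_n$ converge to $z$ in $\Gamma$. So the curves $\iota(\partial U_n)$ bound disks $V_n$ which converge to the point $\iota(z)$.

Each of the two components in Lemma~\ref{lem:sides} is mapped into one side of $\iota(\partial U_n)$. These sides are different. Indeed, Lemma~\ref{lem:cross} gives tame crosscuts of $U_n$ and of $S\setminus\ol{U_n}$ with interlaced endpoints. Their images are disjoint, so they cannot be crosscuts of the same disk.

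For large $n$ we have $w\notin\ol{U_n}$ and $\iota(w)\notin V_n$, and hence $\iota(Y\cap U_n)\subset V_n$. By Lemma~\ref{lem:trunc}(b) there are points $z_n\in Y\cap U_n$ with $f(z_n)>f(z)+1$. Then $\iota(z_n)\to\iota(z)$, although $z_n$ does not converge to $z$ in $\Gamma$. This is a contradiction.

\smallskip
(d) Let $\Psi$ be a self-homeomorphism of $\Gamma$. For a tame disk $U$, Lemma~\ref{lem:sides} shows that $\Psi(Y\cap U)=Y\cap U^\Psi$ for one of the disks $U^\Psi$ bounded by $\Psi(\partial U)$. Since $Y$ is dense, $U\subset V$ implies $\ol{U^\Psi}\subset\ol{V^\Psi}$.

For $z\in S$, let $K_z$ be the intersection of the sets $\ol{U^\Psi}$ over all tame disks $U\ni z$. It suffices to intersect along a nested sequence shrinking to $z$, so $K_z$ is a continuum. Moreover, $Y\cap K_z=\Psi(Y\cap\{z\})$ has at most one point. A non-degenerate continuum contains at least two points of $Y$, because it meets the boundaries of small tame disks around two of its points. Thus $K_z$ is a single point $\Phi(z)$.

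The map $\Phi$ extends $\Psi$. It is continuous because $\Phi(U)\subset\ol{U^\Psi}$ for every tame disk $U$. The same construction for $\Psi^{-1}$ gives a continuous map which is inverse to $\Phi$ on the dense set $Y$, and hence on $S$.
\end{proof}

\section{Proof of Theorem 3}

We exhibit a quantity with non-atomic law which a homeomorphism would have to match with one of countably many candidates. Yearwood \cite{Yea} uses the same scheme, with a different quantity, to distinguish independent SLE curves.

For a lower semicontinuous $f:S\to[0,\infty]$ and $p,q\in S$, let
\[
\rho(p,q)=\sup\{s\in\R:\ p\text{ and }q\text{ lie in one component of }\{f>s\}\}.
\]
Call $\rho(p,q)$ a \emph{saddle value} of $f$ if it is less than $\min(f(p),f(q))$. In that case, by lower semicontinuity, neither the value nor the inequality changes when $p$ and $q$ are moved slightly. So the set $R(f)$ of saddle values is countable. It is unchanged when $f$ is composed with a homeomorphism of $S$.

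\begin{lemma}\label{lem:saddle}
For $f=D_h(0,\cdot)$, there is a random variable $\rho_*\in R(f)$ whose law has no atoms.
\end{lemma}

\begin{proof}
Let $r=\min_{|z|\ge1/4}f(z)$, which is positive and finite. The set $\{f>r/2\}$ has infinitely many components \cite[Proposition 1.14]{Pfe}. Rational points $p,q$ in two different components satisfy
\begin{equation}\label{eq:saddle}
0<\rho(p,q)<\min(r,f(p),f(q)).
\end{equation}
Here positivity holds because $f$ has a positive minimum on any path from $p$ to $q$ which avoids $0$. Let $\rho_*=\rho(p,q)$ for the first rational pair, in a fixed enumeration, which satisfies \eqref{eq:saddle}. Then $\rho_*$ depends only on the function $\min(f,r)$. Multiplying this function by a positive constant multiplies $\rho_*$ by the same constant.

Let $\psi$ be smooth, compactly supported in the open unit disk, and equal to $1$ on $\{|z|\le1/3\}$. Orthogonal projection for the Dirichlet inner product gives $h=Z\psi+h^\perp$, where $Z$ is a non-degenerate Gaussian variable independent of $h^\perp$. Now $\min(f(z),r)$ is the infimum of the $D_h$-lengths of paths from $0$ in $\{|w|\le1/4\}$ which end at $z$ or on the boundary circle. By Weyl scaling, $\rho_*$ equals $e^{\xi Z}$ times a positive, finite function of $h^\perp$. Its law therefore has no atoms.
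\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
If $f'\circ\Phi=f$, then $\rho_*\in R(f)=R(f')$. Conditionally on $f'$, the set $R(f')$ is fixed and countable. By Lemma~\ref{lem:saddle}, the probability that it contains $\rho_*$ is zero.
\end{proof}

\end{document}
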